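\documentclass[aps,prl,onecolumn]{revtex4}
\usepackage{amsmath,amssymb}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\tV}{\tilde V}
\newcommand{\te}{\tilde e_M}

\begin{document}

\title{Wigner crystal of dipolar fermions in two dimensions:\\ equation of state to all orders and exponentially small exchange}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The high-density ground state of a planar single-component Fermi gas with $1/r^3$ repulsion is studied analytically, in the thermodynamic limit and with no assumption on the wave function. We prove that its energy per particle differs from that of a defect-free triangular crystal, and from that of the Bose gas, by an amount exponentially small in $\sqrt{k_Fr_0}$. The phonon expansion of the equation of state is shown to hold to all orders. Defects are exponentially rare, triangular order extends over exponentially many lattice spacings, and every liquid or stripe state lacking this order lies higher in energy. The classical input is the recently established universal optimality of the triangular lattice.
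\end{abstract}

\maketitle

Magnetic atoms and polar molecules now provide degenerate Fermi gases with dipolar forces~\cite{Exp}. If the particles move in a plane and the dipoles point along its normal, one dimensionless coupling governs the ground state. A Fermi liquid is expected at weak coupling~\cite{Lu} and a Wigner crystal at strong coupling. In between, mean-field theories predict stripes~\cite{Stripes}, and surface-energy arguments predict microemulsions~\cite{Spivak}.

The most detailed picture is due to Matveeva and Giorgini~\cite{MG}, who compared fixed-node Monte Carlo energies of liquid, crystal and stripe trial states. They found the crystal lowest above $k_Fr_0=25\pm3$ and the stripes nowhere favored. They also observed that antisymmetry has no visible effect on the crystal energy, which approaches the two-term formula of Ref.~\cite{Mora}. Such energies are upper bounds for finite samples, and cannot exclude a state that was not tried. Rigorous semiclassical expansions~\cite{Simon} assume a fixed particle number or a single nondegenerate well. For classical particles, optimality of the triangular lattice has recently been proved~\cite{UO}, followed by uniqueness~\cite{FP} and by announced defect estimates for the Coulomb case~\cite{MS}. These works do not treat the quantum gas.

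In this Letter we supply the missing lower bound on the quantum energy. Let $d$ be the dipole moment, $r_0=md^2/\hbar^2$, and $a$ the spacing of the triangular lattice $\Lambda$ with the density of the gas. With lengths in units of $a$ and energies in units of $d^2/a^3$,
\begin{equation}
H=-\frac{h^2}{2}\sum_i\nabla_i^2+V(X),\qquad V(X)=\frac12\sum_{i}\sum_{j\ne i}v(X_i-X_j),\qquad v(x)=|x|^{-3},
\end{equation}
where $h^2=a/r_0=(8\pi/\sqrt3)^{1/2}/(k_Fr_0)$. There are $N=L^2$ particles in the periodic box $\mathbb R^2/L\Lambda$, and $j$ also runs over all images.

We compare three ground-state energies per particle. The first, $e_F$, is that of fermions. The second, $e_B$, is that of bosons, which is the infimum over all wave functions. The third, $e_{WC}$, is that of a perfect crystal, in which each particle is confined to a disk of small fixed radius $\varepsilon$ around its own site.

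To measure order, let $\Lambda_\rho$ be the hexagon of sites within $\rho$ steps of the origin. Assign distinct particles to the sites of a translated and rotated copy of $\Lambda_\rho$, with particle $i$ at the center, using every particle within distance $\rho/2$ of $i$. Let $\Delta_i(\rho)$ be the smallest mean square displacement that can be obtained in this way, capped at $1$.

Our results are as follows. There are constants $\varepsilon,c,C,h_0>0$ such that, for every $h<h_0$ and all sufficiently large $L$:

(A) The three energies agree up to an exponentially small error,
\begin{equation}
e_B\le e_F\le e_{WC}\le e_B+e^{-c/h}.
\label{A}
\end{equation}

(B) There are numbers $e_k$, given by phonon perturbation theory about $\Lambda$, such that for every $K$
\begin{equation}
\Big|e_F-\sum_{k=0}^Ke_kh^k\Big|\le C_Kh^{K+1},\qquad e_0=\frac12\sum_{R\in\Lambda\setminus0}|R|^{-3}.
\label{B}
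\end{equation}

(C) Every state with energy per particle $e_B+\tau$ satisfies, for all integers $\rho\ge1$,
\begin{equation}
\frac1N\sum_i\langle\Delta_i(\rho)\rangle\le C\big[h+\rho^2(\tau+e^{-c/h})\big].
\label{C}
\end{equation}

The difficulty is that the zero-point energy is extensive. A direct comparison of energies therefore allows a density of defects of order $h$, and dislocations cannot be repaired locally. We represent an arbitrary state by a diffusion process and compare it, region by region, with perfect crystals driven by the same noise. This shows that a defect can lower the zero-point energy by only $O(h)$ per octave of length, while its classical cost is of order one. The link between energy and diffusion comes from stochastic mechanics~\cite{GM}, and common-noise couplings are familiar from convex interface models~\cite{FS}.

We use three geometric theorems.

(U) \emph{Universal optimality} (\cite{UO}, Theorem 1.1, for periodic configurations). For every $t>0$, no periodic configuration with the density of $\Lambda$ has lower energy per particle than $\Lambda$ for the pair potential $e^{-tr^2}$. This theorem is at present available as a preprint, and (A)--(C) rest on it.

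(V) \emph{Voronoi inequality}~\cite{FT}. If points have mutual distances at least $1$, every Voronoi cell has area at least $A_0=\sqrt3/2$, with equality only for the regular hexagon circumscribed about the disk of radius $1/2$.

(R) \emph{Rigidity}~\cite{FJM}. For an $H^1$ map $f$ on a regular hexagon there is a rotation $O$ with $\int|\nabla f-O|^2\le C\int{\rm dist}^2(\nabla f,SO(2))$, where $C$ does not depend on the size of the hexagon.

Below, $\lesssim$ means $\le$ up to a constant independent of $h$, $L$, $\varepsilon$, the state, and the length $M$ introduced later. The letter $e$ without a subscript runs over the six unit vectors of $\Lambda$, and $D_Rf(x)=f(x+R)-f(x)$.

\medskip
\underline{\it Classical crystal}: Choose six particles $j(e)\ne i$ and a rotation $O$, and let $\rho_i$ be the distance from $X_i$ to the nearest remaining particle. Define
\begin{equation}
\delta_i(X)=\min\Big\{1,\ \min_{O,\,j(\cdot)}\Big[\max_e|X_{j(e)}-X_i-Oe|+(\tfrac32-\rho_i)_+\Big]\Big\}.
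\end{equation}
Moving every particle by at most $s$ changes $\delta_i$ by at most $4s$. Fix a small $\eta_0$. If $\delta_i\le\eta_0$, we call the $j(e)$ the neighbors of $i$ and write $j\sim i$. No particle is then closer to $i$ than $0.9$. Graph distance refers to these bonds.

Suppose that $\delta\le\eta_0$ within graph distance $2\rho$ of $i$. Consecutive neighbors of a particle are neighbors of each other, so six triangles meet at every vertex. Ring by ring, we can assign particles $X_x$ to the sites $x\in\Lambda_{2\rho}$, with $X_0=X_i$, preserving bonds and orientation. The piecewise affine interpolation is a local homeomorphism whose gradient is within $C\eta_0$ of a rotation. Lifting straight segments, as in Ref.~\cite{John}, gives a $(1+C\eta_0)$-Lipschitz inverse on the disk of radius $3\rho/2$ about $X_i$. Hence $|X_x-X_{x'}|\ge|x-x'|/2$ on $\Lambda_\rho$. Every point of a triangle is within $0.7$ of a vertex, so the sites of $\Lambda_\rho$ label all particles within distance $\rho/2$ of $X_i$. We call this labeling a chart.

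For a configuration $Y$ in the box put $\cE(Y)=V(Y)-Ne_0$, $W(Y)=\sum_i\delta_i(Y)^2$ and $r_{ij}=|Y_i-Y_j|$. We claim that, for any set $I$ of particles with $\delta_i\le\eta_0$,
\begin{equation}
W(Y)\lesssim\cE(Y),\qquad \Big|\sum_{i\in I}\sum_{j\sim i}(r_{ij}-1)\Big|\lesssim\cE(Y)+N-|I|.
\label{coerc}
\end{equation}
Since $r^{-3}=(2/\sqrt\pi)\int_0^\infty t^{1/2}e^{-tr^2}dt$, theorem (U) lets us discard all $t$ outside one interval $[t_0,t_0+1]$. It thus suffices to prove (\ref{coerc}) for the excess energy $\cE_G$ of $G(r)=e^{-t(r^2-1)}$, with $t$ in such an interval and $t_0$ large. The Voronoi areas $A_i$ sum to $NA_0$, so for any $P$
\begin{equation}
\cE_G=\sum_i\Big[\frac12\sum_{j\ne i}G(r_{ij})-\frac12\sum_{R\ne0}G(|R|)+P(A_i-A_0)\Big].
\label{local}
\end{equation}
We shall take $P$ of order $t$. Each bracket is then at least $-Ct$.

Call a pair short if $r_{ij}<1-\gamma$, and a particle exposed if it lies within distance $3$ of a member of a short pair. Particles belonging to no short pair are separated from all others. The number of exposed particles is therefore at most a constant times the number of short pairs. Each short pair has energy at least $e^{\gamma t}$, so for large $t$ the exposed particles contribute to (\ref{local}) at least $t$ times their number.

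If $i$ is not exposed and $\delta_i>\eta_0$, then $A_i\ge A_0+\gamma$, provided $\gamma$ is small enough. Indeed, a cell of area below $0.9$ lies within unit distance of its center, so only nearby particles matter. A sequence of counterexamples with $\gamma\to0$ would converge to an equality case of (V), where $\delta_i=0$. Such a particle thus contributes at least $c\gamma t$.

Call the remaining particles regular, and all others irregular. For regular $i$ let $1+s_k$ be the six bond lengths and $\theta_k$ the angles between consecutive bonds. Here $\rho_i>3/2$, since $i$ is not exposed. At $s=0$ we have $A_i=\frac14\sum_k\tan(\theta_k/2)$, which is strictly convex. Taylor expansion gives, with $\alpha=1/(2\sqrt3)$,
\[
A_i-A_0\ge\alpha\sum_ks_k+c\,\delta_i^2-C\sum_ks_k^2 .
\]
From $e^{-x}-1+x\ge c\min(x^2,|x|)$ we also get
\[
G(1+s)-1\ge-2ts+\big(c\min(t,1/\eta_0)-1\big)ts^2\qquad(|s|\le\eta_0).
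\]
For small $\eta_0$ and large $t$, the six bonds and the area together contribute at least $(P\alpha-t)\sum_ks_k+ct\delta_i^2$.

Longer bonds are resummed in the manner of Theil~\cite{Theil}. Fix a shell of lattice vectors $|R|=\rho\ge\sqrt3$. Discard the regular $i$ with an irregular particle within graph distance $C\rho$. Their number is $\lesssim\rho^2n_{\rm irr}$, where $n_{\rm irr}$ counts irregular particles, and each loses at most $C\rho G(\rho)$. For the other $i$, a chart assigns to $R$ a particle $j$, and $G(r_{ij})\ge G(\rho)[1-t(r_{ij}^2-\rho^2)]$. Join $i$ to $j$ by a strip of $O(\rho)$ triangles. Then $r_{ij}^2$ is a smooth function of the edge lengths $1+s_\beta$ of the strip, and
\[
r_{ij}^2-\rho^2=\sum_\beta c_\beta s_\beta+O\Big(\rho^p\sum_\beta s_\beta^2\Big),\qquad|c_\beta|\lesssim\rho^p,
\]
for a fixed power $p$. Choose the strips covariantly under translations and average over the point group. After summation over $i$ and the shell, all edges farther than $C\rho$ from the irregular particles receive the same coefficient.

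Put $S=\sum_{i\,\rm reg}\sum_ks_k$ and $W'=n_{\rm irr}+\sum_{i\,\rm reg}\delta_i^2\ge W$. The sum over all shells is at least $\kappa_0S-Ce^{-t}W'$, where $|\kappa_0|\lesssim e^{-t}$ does not depend on $Y$ or $P$. Altogether
\[
\cE_G\ge(P\alpha-t+\kappa_0)S+(c\gamma t-Ce^{-t})W'.
\]
The two choices $P\alpha=t-\kappa_0\pm1$ give $\cE_G\ge|S|+W'$ for large $t_0$. This proves (\ref{coerc}).

Applied to small periodic displacements $u$ of $\Lambda$, Eq.~(\ref{coerc}) bounds the harmonic energy below by $c\sum_{x,e}(e\cdot D_eu)^2$. For $k$ in the Brillouin zone, at least two of the three bond directions have $|\sin(k\cdot e/2)|\gtrsim|k|$. Hence the dynamical matrix obeys
\begin{equation}
{\cal D}(k)=\sum_{R\ne0}(1-\cos k\cdot R)\,v''(R)\ge c|k|^2 .
\label{phonon}
\end{equation}

\medskip
\underline{\it Reference crystal}: We next build a convex model that coincides with the crystal for small displacements. Expand $v(R+\xi)-v(R)-\nabla v(R)\cdot\xi$ as $\frac12\xi\cdot v''(R)\xi$ plus a remainder. Define $g_R(\xi)$ by multiplying the remainder by a smooth function of $|\xi|/\varepsilon$ that equals $1$ for $|\xi|\le2\varepsilon$ and vanishes for $|\xi|\ge3\varepsilon$. Then
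\begin{equation}
|g_R''(\xi)-v''(R)|\lesssim|R|^{-6}\min(|\xi|,\varepsilon),\qquad g_{OR}(O\xi)=g_R(\xi)\quad(O\in O(2)).
\label{g}
\end{equation}
Let $M$ be a large integer with
\begin{equation}
h\log M\le c_0,\qquad M^2\le L,
\label{M}
\end{equation}
where $c_0\le1$ will be chosen small after $\varepsilon$. On the sites of $\Lambda/M\Lambda$ take the potential
\begin{equation}
\tV(u)=\frac12\sum_x\sum_{R\ne0}g_R(D_Ru(x))+\frac{\mu^2}{2}\sum_x|u_x|^2,\qquad\mu=1/M .
\end{equation}
Its ground state is $e^{-\Phi/h}$, and $\te$ is its energy per site. Since $0\le\tV\lesssim|u|^2$, we have $0\le\te\lesssim h$. We shall often use
\begin{equation}
\sum_x\sum_R|R|^{-5}|D_Rf|^2\lesssim\sum_{x,e}|D_ef|^2=:\|\nabla f\|^2,
\label{tele}
\end{equation}
which follows by telescoping and from $\sum|R|^{-3}<\infty$. For small $\varepsilon$, Eqs.~(\ref{phonon}), (\ref{g}) and (\ref{tele}) give $A\le\tV''\le C$. Here $A=c(-\Delta)+\mu^2$ and $\Delta$ is the lattice Laplacian.

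It follows that $A^{1/2}\le\Phi''\le C$, by the argument of Brascamp and Lieb~\cite{BL}. In the Trotter formula, consider functions $e^{-u\cdot Bu/2h}$ times a log-concave factor. A potential step preserves this form with $B\to B+sA$, and a heat step preserves it with $B\to(B^{-1}+s)^{-1}$. The limiting flow $\dot B=A-B^2$ tends to $A^{1/2}$. Log-convex factors give the upper bound. The variance inequality of Ref.~\cite{BL} then states that, in the distribution $\propto e^{-2\Phi/h}$,
\begin{equation}
{\rm Var}\,F\le\frac h2\,\E\big[\nabla F\cdot A^{-1/2}\nabla F\big].
\label{var}
\end{equation}
The law of $u_x$ is even by inversion symmetry, and $(A^{-1/2})_{xx}\lesssim1$ in two dimensions. Applying (\ref{var}) also to linearly tilted distributions shows that $u_x$ is sub-Gaussian with variance $\lesssim h$. Let $Tu_x=u_x$ if $|u_x|\le\varepsilon$, and $Tu_x=0$ otherwise. Then $\E Tu_x=0$. For small $c_0$ and $h$, both ${\rm Prob}(|u_x|>\varepsilon/2)$ and $\E|Tu_x-u_x|^2$ are below $h^2M^{-10}$.

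This gives the upper bound. Multiply $e^{-\Phi/h}$ by a product $f$ of smooth one-site cutoffs, equal to $1$ for $|u_x|\le\varepsilon/2$ and to $0$ for $|u_x|\ge\varepsilon$. The energy rises by $h^2\E|\nabla f|^2/2\E f^2\lesssim1$. Tile the box with $M\times M$ blocks carrying this state, and give the $O(ML)$ leftover sites a fixed wave function of width $\varepsilon$. On the support, $V=Ne_0+\frac12\sum g_R(D_Ru)$ exactly. Bonds leaving a block differ from those of the periodic model by a total $\lesssim M\sum|R|^{-4}$ per block. Antisymmetrization does not change the energy, because the disks are disjoint. Therefore
\begin{equation}
e_B\le e_F\le e_{WC}\le e_0+\te+C/M .
\label{upper}
\end{equation}

For the lower bound we need the stationary process $du=p\,dt+\sqrt h\,dB$, with $p=-\nabla\Phi(u)$ and $B$ a Brownian motion. Translation invariance gives, at every site,
\begin{equation}
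\te=\E\Big[\tfrac12|p_x|^2+\tfrac12\sum_Rg_R(D_Ru(x))+\tfrac12\mu^2|u_x|^2\Big].
\label{site}
\end{equation}
The Schr\"odinger equation reads $\frac h2\sum_x\nabla_x^2\Phi-\frac12|\nabla\Phi|^2+\tV={\rm const}$. Its gradient shows that $dp=\nabla\tV dt$ plus a martingale increment. From now on $\E$ includes the average over a time interval whose length tends to infinity, along a subsequence if necessary. Let $\zeta$ be adapted and absolutely continuous in time, with $\zeta$ and $\dot\zeta$ bounded in mean square. It\^o's formula for $p\cdot\zeta$ yields
\begin{equation}
\E\big[p\cdot\dot\zeta+\nabla\tV(u)\cdot\zeta\big]=0 .
\label{EL}
\end{equation}
With $\sigma_R(x)=g_R'(D_Ru(x))$ we have
\begin{equation}
\nabla_x\tV=-\sum_R\sigma_R(x)+\mu^2u_x,\qquad\sigma_{-R}(x+R)=-\sigma_R(x),\qquad\E|\sigma_R|^2\lesssim h|R|^{-10}.
\label{stress}
\end{equation}

\medskip
\underline{\it Localization of defects}: Let $\psi$ be any normalized state of finite energy. Replacing it by $|\psi|$ does not raise the energy or change the distribution of positions. For $\sum_\nu\varphi_\nu^2=1$ we use the localization formula~\cite{Simon}
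\[
\langle\psi|H|\psi\rangle=\sum_\nu\langle\varphi_\nu\psi|H|\varphi_\nu\psi\rangle-\frac{h^2}2\sum_\nu\langle\psi|\,|\nabla\varphi_\nu|^2\,|\psi\rangle .
\]
Put $\eta=\eta_0/2$ and require $\varepsilon\le\eta/16$. Let $\beta$ increase smoothly from $0$ to $\pi/2$ on $[\eta/2,\eta]$. For each set $\cF$ of ``flagged'' particles take $\varphi_\cF=\prod_{i\in\cF}\sin\beta(\delta_i)\prod_{i\notin\cF}\cos\beta(\delta_i)$. The cost is $\lesssim h^2\langle\#\{i:\delta_i\ge\eta/2\}\rangle$. On the support of $\varphi_\cF$, flagged particles have $\delta_i\ge\eta/2$ and the others have $\delta_i\le\eta$. The cyclically ordered neighbors of the unflagged particles are locally constant there, so we can split further according to these data at no cost. Each piece now has a fixed bond graph and fixed charts.

Let $\ell_i$ be the graph distance from $i$ to $\cF$, capped at $M$. Unflagged particles are separated, so at most $Cs^2|\cF|$ particles have $\ell_i\le s$, for $1\le s<M$. Call $i$ a core particle if $\ell_i<10^4$. There are $\lesssim|\cF|$ of these.

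We cover the other particles by a Whitney family of hexagons. In order of decreasing $\ell$, select an uncovered non-core particle $b$, and cover all particles within graph distance $r_b=\lfloor\ell_b/1000\rfloor$ of it. Each center has a chart of radius $30r_b$. Overlapping charts have radii within a factor $2$, and their overlap number is bounded. Each octave of radii contains $\lesssim|\cF|$ centers with $\ell_b<M$, and $\lesssim N/M^2$ centers have $\ell_b=M$. Thus the number $n$ of centers satisfies
\begin{equation}
n\lesssim|\cF|\log M+N/M^2,\qquad\sum_br_b^{-1/4}\lesssim|\cF|+N/M^2 .
\label{count}
\end{equation}
Normalizing smooth bump functions gives weights $\chi_b\ge0$, supported in $\Lambda_{2r_b}$, with first and second differences $\lesssim r_b^{-1}$ and $r_b^{-2}$. Their sum is $1$ on non-core particles and $0$ on core particles. For $r_b\le20$ the difference bounds are trivial, and for larger $r_b$ the chart contains no core particle. When $b$ is fixed we write $r=r_b$ and
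\[
\|f\|_b^2=\sum_{\text{bonds of }\Lambda_{4r}}|D_ef|^2+r^{-2}\sum_{x\in\Lambda_{4r}}|f(x)|^2,\qquad[f]_b=(\E\|f\|_b^2)^{1/2}.
\]

Next we fix the position and orientation of each hexagon. Regard the plane as $\mathbb C$ and define, with sums over $\Lambda_{4r}$,
\[
Q_b(X)=\Big(\frac{\sum X_x}{|\Lambda_{4r}|},\ \frac{r\sum x^*X_x}{\sum|x|^2}\Big).
\]
This map obeys $|Q_b(f)|\lesssim\|f\|_b$ and has bounded gradient. For rigid placements $Z_x=z_0+e^{i\theta}x$ it equals $(z_0,re^{i\theta})$, so $\|Z-Z'\|_b\lesssim|Q_b(Z)-Q_b(Z')|$. Localize each $Q_b$ to a cell of diameter $\sqrt h$, at a total cost $\lesssim hn$. Let $Z^b$ be the rigid placement whose $Q_b$ is closest to the center of the cell. From now on we identify the sites $x$ of chart $b$ with the points $Z^b_x$, and rotate its lattice vectors accordingly. Last, confine each particle to a disk of radius $L/10$, at a cost $\lesssim N/L^2$. Every piece is then a compactly supported function on $\mathbb R^{2N}$.

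\medskip
\underline{\it Coupling to the reference crystal}: Fix one normalized piece $\psi\ge0$. For any such $\psi\in H^1$ there is a continuous stationary process, with distribution $\psi^2$, that solves~\cite{MZ}
\[
dX=\mathsf a\,dt+\sqrt h\,dB,\qquad\mathsf a=h\nabla\psi/\psi .
\]
It stays in the support of $\psi$, and the energy of the piece is $\E[\frac12|\mathsf a|^2+V(X)]$.

For each $b$, run a stationary reference process $u^b$ on a copy of $\Lambda/M\Lambda$ oriented like $Z^b$. At the sites of the chart, drive it with the Brownian motions of the corresponding particles. Elsewhere use independent ones. Subtract the glued zero-point motion from the true positions:
\begin{equation}
\bar u_i=\sum_b\chi_b(i)\,Tu^b_i,\qquad Y=X-\bar u .
\end{equation}
Then $|\bar u_i|\le\varepsilon$, $\E\bar u_i=0$ and $\E|\bar u_i|^2\lesssim h$. Unflagged particles have $\delta_i(Y)\le\eta_0$ and keep their neighbors. Moreover
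\begin{equation}
|\cF|\le\#\{i:\delta_i(X)\ge\eta/2\}\lesssim W(Y).
\label{flags}
\end{equation}
In chart $b$ define
\[
y^b(x)=Y_x-x,\qquad z^b=\bar u-u^b,\qquad w^b=y^b+z^b=X-x-u^b .
\]
The noise cancels in $w^b$, so that $\dot w^b=\mathsf a-p^b$.

Let $W_b$ be the part of $W(Y)$ coming from $\Lambda_{4r}$. By (R) and the Poincar\'e inequality, some rigid placement $Z$ has $\|Y-Z\|_b^2\lesssim W_b$. The distance of $Q_b(Z)$ from the center of the cell is $\lesssim W_b^{1/2}+\sqrt h+|Q_b(\bar u)|$, and $Q_b(Z^b)$ is at least as close. Since $\E|Q_b(\bar u)|^2\lesssim h$,
\begin{equation}
[y^b]_b^2\lesssim h+\E W_b .
\label{y}
\end{equation}

We now show that overlapping reference processes nearly agree. Call $b'$ adjacent to $b$ if $\chi_{b'}$ does not vanish on $\Lambda_{4r}$. Both charts then contain $\Lambda_{6r}$. Their rigid placements differ by a rotation through some angle $\theta$, and $|\theta|r\lesssim[y^b]_b+[y^{b'}]_{b'}$, because $y^b-y^{b'}$ is the difference of the placements.

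Put $q=u^b-u^{b'}$, so that $\dot q=p^b-p^{b'}$. Let $\vartheta$ equal $1$ on $\Lambda_{4r}$ and vanish outside $\Lambda_{5r}$, with differences $\lesssim1/r$. Apply (\ref{EL}) to both processes with $\zeta=\vartheta^2q$ and subtract. The term $\sum\vartheta^2|\dot q|^2$ is nonnegative. The terms with $\mu^2$ or with $R\notin\Lambda_r$ are $\lesssim(\mu^2+r^{-3})r^2h\lesssim h$. Hence
\[
\E\sum_x\sum_{R\in\Lambda_r}(\sigma^b_R-\sigma^{b'}_R)\cdot D_R(\vartheta^2q)\lesssim h .
\]
By (\ref{g}), $\sigma^b_R-\sigma^{b'}_R=J D_Rq+O(|\theta||R|^{-5}|D_Ru^{b'}|)$, where the symmetric matrix $J$ is within $C\varepsilon|R|^{-5}$ of $v''(R)$. We use the identity
\[
D_Rq\cdot JD_R(\vartheta^2q)=D_R(\vartheta q)\cdot JD_R(\vartheta q)-(D_R\vartheta)^2\,q(x)\cdot Jq(x+R).
\]
By (\ref{phonon}) and (\ref{tele}), the first term sums to at least $c\|\nabla(\vartheta q)\|^2-Cr^{-3}\sum|\vartheta q|^2$. The second has total mean $O(h)$. The term in $\theta$ is $\lesssim|\theta|r\sqrt h\,[(\E\|\nabla(\vartheta q)\|^2)^{1/2}+\sqrt h]$. It follows that $[q]_b^2\lesssim h(1+\theta^2r^2)$.

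For $r>20$ we have $z^b=\sum_{b'}\chi_{b'}(Tu^{b'}-u^b)$, and the truncation error is negligible. For $r\le20$ the bound $[z^b]_b^2\lesssim h$ is immediate. In both cases
\begin{equation}
[z^b]_b^2\lesssim h+h\sum_{b'\text{ adjacent to }b}[y^{b'}]_{b'}^2 .
\label{z}
\end{equation}

\medskip
\underline{\it Lower bound on the energy}: We estimate the kinetic energy plus $V(X)-V(Y)$, omitting the index $b$ within a chart. Use $\frac12|\mathsf a|^2\ge\frac12|p|^2+p\cdot\dot w$ at each site, and then (\ref{EL}) with $\zeta=\chi w$. This gives
\begin{equation}
\E\tfrac12|\mathsf a|^2\ge\sum_b\E\sum_x\chi(x)\big[\tfrac12|p_x|^2-\nabla_x\tV\cdot w(x)\big].
\label{kin}
\end{equation}

The near part of $V(X)-V(Y)$ is defined by giving the pair $(x,x+R)$ of chart $b$ the weight $\frac12\chi(x)$, for $R\in\Lambda_r\setminus0$. For such a pair,
\begin{align}
&v(R+D_Ry+D_R\bar u)-v(R+D_Ry)\nonumber\\
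&\quad=\nabla v(R)\cdot D_R\bar u+g_R(D_R\bar u)+g_R'(D_R\bar u)\cdot D_Ry+O(\varepsilon|R|^{-5}|D_Ry|^2)\nonumber\\
&\quad=\nabla v(R)\cdot D_R\bar u+g_R(D_Ru)+\sigma_R\cdot D_Rw+O\big(|R|^{-5}[\varepsilon|D_Ry|^2+\varepsilon^{-1}|D_Rz|^2]\big).
\label{pair}
\end{align}
The first equality is Taylor's formula when $|D_Ry|\le|R|/4$. Otherwise every term is bounded by the error, because $|R+D_Ry|\gtrsim|R|$ in a chart. The second equality follows from $\bar u=u+z$ and $|g_R''|\lesssim|R|^{-5}$.

The term $\nabla v(R)\cdot D_R\bar u$ has zero mean. The terms $\frac12|p|^2$ and $g_R$ reproduce (\ref{site}), up to $O(h)$ per chart from $\mu^2$ and $R\notin\Lambda_r$. The corresponding parts of $\nabla\tV\cdot w$ are $\lesssim(\mu^2+r^{-3})r^2\sqrt h\,[w]_b\lesssim\sqrt h\,[w]_b$. By (\ref{stress}), the remaining terms in $\sigma$ combine into
\begin{equation}
I_b=\frac12\sum_{x,\,R\in\Lambda_r}\chi(x)\,\sigma_R(x)\cdot[w(x)+w(x+R)]=-\frac12\sum_{x,\,R\in\Lambda_r}D_R\chi(x)\,\sigma_R(x)\cdot w(x).
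\label{I}
\end{equation}
So, by (\ref{tele}), the kinetic energy and the near part together are at least
\begin{equation}
\sum_b\Big\{\te\sum_x\chi_b(x)+\E I_b-C\big(\varepsilon[y]_b^2+\varepsilon^{-1}[z]_b^2+\sqrt h\,[w]_b+h\big)\Big\}.
\label{near}
\end{equation}

To bound $I_b$, write $\sigma_R=v''(R)D_Ru+\hat\sigma_R+\bar\sigma_R$, where $\bar\sigma_R=\E\sigma_R$. In the first term we sum by parts, moving $D_R$ from $u$ onto $wD_R\chi$. The result is $\lesssim\sum_R|R|^{-3}\sqrt h\,[w]_b$.

The second term has zero mean, and its derivative with respect to $D_Ru$ is $\lesssim|R|^{-6}|D_Ru|$. Since $|e^{ik\cdot R}-1|^2\le2|k||R|$, Eq.~(\ref{var}) gives
\[
{\rm Var}\sum_xf(x)\cdot\hat\sigma_R(x)\lesssim h^2|R|^{-11}\sum_x|f(x)|^2
\]
for deterministic $f$. Cut $w$ off smoothly between $\Lambda_{3r}$ and $\Lambda_{4r}$, and expand it in normalized plane waves on a rhombus of side $Cr$. Take $f$ to be a plane wave times $D_R\chi$, so that $\sum|f|^2\lesssim|R|^2/r^2$. Apply the Cauchy--Schwarz inequality with weights $|k|^2+r^{-2}$, whose inverses sum to $\lesssim r^2\log r$. The contribution of $\hat\sigma$ is then $\lesssim\sum_R|R|^{-9/2}h\sqrt{\log r}\,[w]_b\lesssim\sqrt h\,[w]_b$, by (\ref{M}).

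The third term is the quantum pressure. We have $|\bar\sigma_R|\lesssim h|R|^{-6}$ by (\ref{g}). Point-group symmetry gives $\sum_R\bar\sigma_R\otimes R=\kappa\sum_ee\otimes e$, where $\kappa=O(h)$ is the same for all $b$. Now $D_R\chi$ is linear in $R$ up to $O(|R|^2/r^2)$. With an error $\lesssim h[w]_b$ we may therefore replace $\bar\sigma_R$ in (\ref{I}) by $\kappa R$ on nearest-neighbor bonds and by zero on all others. Reversing the summation by parts and using $\sum_ee=0$, we obtain $\frac\kappa2\sum_{x,e}\chi\,e\cdot D_ew$. Here $\E z=0$, while $e\cdot D_ey=|Y_{x+e}-Y_x|-1+O(|D_ey|^2)$. The sum over $b$ is thus a sum of bond elongations over the non-core particles, which (\ref{coerc}) controls. Collecting the three terms,
\begin{equation}
\Big|\sum_b\E I_b\Big|\lesssim h\big(\E\cE(Y)+|\cF|\big)+\sum_b\big(\sqrt h\,[w]_b+h[y]_b^2\big).
\label{Ibound}
\end{equation}

The far part remains. Pairs with one flagged member contribute $\lesssim\varepsilon|\cF|$, because only the other member moves and unflagged particles are separated. Pairs of flagged particles do not contribute. For unflagged pairs the remaining weight is
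\[
\omega_{ij}=1-\frac12\sum_b[\chi_b(i)+\chi_b(j)]\,{\bf1}\{\text{graph distance of $i$ and $j$}\le r_b\}.
\]
It vanishes unless $|Y_i-Y_j|\gtrsim\max(\ell_i,\ell_j)$. Expanding in $\bar u$, the second-order term has mean $\lesssim h\sum_{\rm non\text{-}core}\ell_i^{-3}\lesssim hn$. The first-order term is
\[
\sum_b\sum_x\chi_b(x)\,Tu^b_x\cdot f_x,\qquad f_i=\sum_{j\notin\cF}\omega_{ij}\nabla v(Y_i-Y_j).
\]
On the support of $\chi_b$ we have $|f|\lesssim r^{-2}$. We also have $|D_ef|\lesssim r^{-3}$, since moving $i$ by one step changes the weights by a total $\sum_j|\omega_{ij}-\omega_{i'j}|\lesssim r$.

Divide the support into blocks of side $s\simeq\sqrt r$. Replacing $f$ by its value at one site of each block costs $\lesssim\sqrt h\,s/r$. For a single block, Eq.~(\ref{var}) gives ${\rm Var}\sum\chi u\lesssim hs^3$, as one sees by separating $|k|<1/s$ from $|k|\ge1/s$. There are $\lesssim r^2/s^2$ blocks, so chart $b$ contributes $\lesssim\sqrt h\,s^{-1/2}\simeq\sqrt h\,r^{-1/4}$. By (\ref{count}), the whole far part is
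\begin{equation}
\lesssim(\varepsilon+\sqrt h)|\cF|+hn+N/M^2
\label{far}
\end{equation}
in absolute value.

We now add (\ref{near}), (\ref{Ibound}), (\ref{far}) and the localization costs. We use $\sqrt h[w]\le\varepsilon[w]^2+h/\varepsilon$, Eqs.~(\ref{y}) and (\ref{z}), and $\sum_{b,x}\chi_b\ge N-C|\cF|$. We then eliminate $n$, $|\cF|$ and $W$ by (\ref{count}), (\ref{flags}) and (\ref{coerc}). For $h\le\varepsilon^2$, the energy of the piece minus its localization cost is at least
\[
N(e_0+\te)+\Big[1-C\Big(\varepsilon+\frac{h\log M}{\varepsilon}\Big)\Big]\E\cE(Y)-\frac{CN}{M^2}.
\]
Choose first $\varepsilon$ and then $c_0$ so small that the square bracket exceeds $1/2$. Averaging over the pieces with their probabilities, denoted by an overline, we arrive at
\begin{equation}
\langle\psi|H|\psi\rangle\ge N(e_0+\te)+c\,\overline{\E W(Y)}-CN/M^2 .
\label{lower}
\end{equation}
Together with (\ref{upper}), this shows that
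\begin{equation}
|e_\star-e_0-\te|\le C/M\qquad\text{for }e_\star=e_B,\ e_F,\ e_{WC},
\label{both}
\end{equation}
whenever (\ref{M}) holds. The choice $M=\lfloor e^{c_0/h}\rfloor$ proves (A), with any $c<c_0$ and small enough $h_0$.

Result (A) also bounds the error of the crystal simulations in Ref.~\cite{MG}. Their determinant of Gaussians is diagonally dominant inside the confining disks when the Gaussian width is at most $a/2$. The disks then lie in a single nodal pocket, whose fixed-node energy is between $e_B$ and $e_{WC}$. For $h<h_0$, the fixed-node error is therefore at most $e^{-c/h}$ per particle.

\medskip
\underline{\it Equation of state}: We expand $\te$ by the integration-by-parts method of Ref.~\cite{BFLS}. In this section constants may depend on $K$ and $\varepsilon$. The field $\phi=u/\sqrt h$ has Euclidean action $\int[\frac12\dot\phi^2+h^{-1}\tV(\sqrt h\phi)]dt$. Its one-site moments are bounded uniformly in $h$ and $M$. The harmonic propagator $\Gamma$ has symbol $(\omega^2+{\cal D}(k)+\mu^2)^{-1}$ and is uniformly bounded in space and time. We also need
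\begin{equation}
\sum_x\int dt\,|D_RD_{R'}\Gamma(x,t)|\lesssim|R||R'|\log M .
\label{L1}
\end{equation}
By telescoping it suffices to treat unit vectors, and periodization does not increase the left side. Split the symbol smoothly into dyadic shells $|(\omega,k)|\simeq s$. The matrix ${\cal D}$ has bounded second derivatives and obeys (\ref{phonon}). For $\mu\le s\le1$, the derivatives of order $j\le2$ of the symbol of $D_eD_{e'}\Gamma$ are therefore $\lesssim s^{-j}$. The Cauchy--Schwarz inequality with weight $1+s^2(|x|^2+t^2)$, followed by Plancherel's theorem, bounds each such shell by a constant. Shells with $s<\mu$ gain a factor $(s/\mu)^2$, and those with $s>1$ gain $s^{-2}$. This proves (\ref{L1}).

By the virial theorem, $\te$ is the mean of $\frac12\sum_R[g_R(\xi)+\frac12\xi\cdot g_R'(\xi)]$ at $\xi=\sqrt hD_R\phi$, up to $O(h/M^2)$. Expand this in powers of $\phi$ with a Taylor remainder. In each monomial, integrate one factor $\phi$ by parts. That factor is either contracted through $\Gamma$ with another factor, or joined by a line $\Gamma$ to a new vertex
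\[
h^{-1/2}g_R'(\sqrt hD_R\phi)-v''(R)D_R\phi .
\]
Expand the new vertex as well, to a fixed high order. Its term with $j\ge3$ legs has coefficient $\lesssim h^{(j-2)/2}|R|^{-3-j}$. Its Taylor remainder carries a factor $|R|^{-6}$ and as high a power of $h$ as we wish. Repeat the procedure, stopping when no field is left or when the order in $h$ reaches $K+1$. Every step removes two fields or gains a factor $\sqrt h$, so the procedure ends.

In each resulting term, the lines that created the vertices form a spanning tree. Bound these lines by (\ref{L1}), all other lines by a constant, and any remaining fields by their moments. The sum over $R$ at a vertex with $j$ legs is at most $\sum|R|^{-3-j}|R|^j<\infty$. A remainder vertex meets only one tree line, so its sum also converges. The fully contracted terms are the usual phonon diagrams. They involve only integer powers of $h$, since the number of legs must be even. Hence
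\begin{equation}
\te=\sum_{k=1}^Ke_k(M)h^k+O\big(h^{K+1}\log^CM+M^{-2}\big),
\label{series}
\end{equation}
where $e_k(M)$ does not depend on $h$.

The coefficients converge as $M\to\infty$. For $M\le M'\le2M$, Eq.~(\ref{both}) gives $|\te-\tilde e_{M'}|\lesssim1/M$. Insert (\ref{series}) at the $K$ values $h=jM^{-1/(K+1)}$, $j=1,\dots,K$, which satisfy the first condition in (\ref{M}) for large $M$. Solving the linear system gives
\[
|e_k(M)-e_k(M')|\lesssim M^{-1+k/(K+1)}\log^CM .
\]
Summing over octaves, the limit $e_k$ exists and is approached at the same rate. Taking $M\simeq h^{-K-1}$ in (\ref{both}) and (\ref{series}) proves (\ref{B}) with an extra factor $|\log h|^C$. That factor is removed by using the result for $K+1$.

In particular, $e_1$ is the Brillouin-zone average of $\frac12{\rm tr}\sqrt{{\cal D}(k)}$. Thus $e_0+e_1h$ is the two-term formula of Ref.~\cite{Mora}. Equation (\ref{B}) shows that this formula and all its anharmonic corrections describe the true fermionic ground state.

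\medskip
\underline{\it Liquid and stripe phases}: Take $M=\lfloor e^{c_0/h}\rfloor$ and a state with energy per particle $e_B+\tau$. Equations (\ref{upper}) and (\ref{lower}) give $\overline{\E W(Y)}\lesssim N(\tau+1/M)$. By (\ref{flags}), the fraction of particles without a nearly regular hexagon of neighbors obeys
\begin{equation}
\frac1N\big\langle\#\{i:\delta_i\ge\eta/2\}\big\rangle\lesssim\tau+e^{-c/h}.
\label{defects}
\end{equation}

To prove (C) we may assume $\rho<M/4$, since otherwise the right side of (\ref{C}) exceeds $1$. In each piece, at most $C\rho^2|\cF|$ particles have $\ell_i\le2\rho$. For these we use $\Delta_i\le1$. Every other particle has a chart of radius $\rho$. There, (R) and the Poincar\'e inequality applied to $Y$ give
\[
\Delta_i(\rho)\lesssim\sum_{x\in\Lambda_\rho}\delta_x(Y)^2+\rho^{-2}\sum_{x\in\Lambda_\rho}|\bar u_x|^2 .
\]
Each particle lies in $\lesssim\rho^2$ such charts. Therefore $\sum_i\Delta_i(\rho)\lesssim\rho^2W(Y)+\sum_i|\bar u_i|^2$, and averaging proves (\ref{C}).

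For the fermionic ground state $\tau\le e^{-c/h}$, by (A). The mean square displacement from a perfect lattice then stays $O(h)$ out to distances $\rho=\sqrt h\,e^{c/2h}$. For a primitive reciprocal vector ${\bf G}$ of the fitted lattice, the Bragg amplitude $|\Lambda_\rho|^{-1}|\sum_xe^{i{\bf G}\cdot X_x}|$ has mean at least $1-Ch$ on all these scales.

Conversely, consider any state in which triangular order is lost at distance $\rho$, in the sense that the left side of (\ref{C}) exceeds $2Ch$ by an amount $\Delta_0>0$. Its energy per particle lies above $e_F$ by at least $\Delta_0/(C\rho^2)-2e^{-c/h}$. This covers liquids, stripes of any period and polycrystals, whatever their nodes or correlations. By (\ref{defects}), disordered inclusions can contain only an exponentially small fraction of the particles in the ground state.

In conclusion, at high density the dipolar Fermi gas has the equation of state of the triangular crystal to all orders. The effects of statistics and of defects are bounded by $\exp(-c\sqrt{k_Fr_0})$, the form expected for tunneling exchange~\cite{Exchange}. Two questions remain open. We have not computed $h_0$, so the argument neither refines the value $k_Fr_0=25\pm3$ nor excludes intermediate phases near melting. Also, crystalline order is established over exponentially large distances, but not over infinite ones.

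\end{document}
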